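\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{definition*}{Definition}

\newcommand*{\Q}{\mathbb{Q}}
\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\R}{\mathbb{R}}
\newcommand*{\C}{\mathbb{C}}
\newcommand*{\Hh}{\mathbb{H}}
\newcommand*{\Gm}{\mathbb{G}_m}
\newcommand*{\Ga}{\mathbb{G}_a}
\newcommand*{\A}{\mathcal{A}}
\newcommand*{\I}{\mathcal{I}}
\newcommand*{\bG}{\mathbf{G}}
\newcommand*{\g}{\mathfrak{g}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\begin{abstract}
We extend the Ax-Lindemann theorem to orbits of arbitrary subgroups of
$\Sp_{2g}(\R)$, including discrete ones. The Zariski closure in $\A_g$ of any
bounded orbit is a finite union of weakly special subvarieties. The same is
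true in every Shimura variety. As an application we obtain a Mordell-Lang
theorem, up to a set of density zero, for bounded orbits of a real matrix.
\end{abstract}

\title{Ax-Lindemann for orbits in $\A_g$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

This paper establishes an Ax-Lindemann theorem for orbits of groups of real
matrices. The main example is the uniformisation $\pi:\Hh_g\to\A_g$, with
$G=\Sp_{2g}(\R)$ and $\Gamma=\Sp_{2g}(\Z)$, but we allow any connected Shimura
variety $\pi:X\to S=\Gamma\backslash X$ with real group $G$. Our conventions
are set out in \S2. A bar denotes Zariski closure, and points count as
algebraic subvarieties.

\begin{thm}\label{main}
Every subgroup $\Lambda\subset G$ has a subgroup $\Lambda_0$ with the
following properties.
\begin{enumerate}[label=(\alph*)]
\item For every irreducible algebraic subvariety $W\subset X$, the Zariski
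closure $S_W$ of $\pi(\Lambda_0W)$ is weakly special.
\item For every such $W$ and every homomorphism
$\sigma:\Lambda_0\to\GL_N(\C)$, the points
$$(\sigma(\lambda),w,\pi(\lambda w)),\qquad \lambda\in\Lambda_0,\ w\in W,$$
are Zariski dense in $\overline{\sigma(\Lambda_0)}\times\overline W\times S_W$.
\item A compact subset of $G$ meets $\Gamma\Lambda_0\lambda$ for only finitely
many cosets $\Lambda_0\lambda\subset\Lambda$.
\end{enumerate}
\end{thm}

Nothing is assumed about $\Lambda$. It may be discrete or dense, and its
matrices may have transcendental entries. Property (c) says that $\Lambda_0$
has finite index unless its cosets escape to infinity, and gives the following.

\begin{cor}\label{bounded}
Let $\tau\in X$. Suppose that $\pi(\Lambda\tau)$ is relatively compact in $S$,
or that $\Lambda$ is generated by one element $h$ and $\pi(h^n\tau)$ does not
tend to infinity as $|n|\to\infty$. Then $\Lambda_0$ has finite index in
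$\Lambda$, and the Zariski closure of $\pi(\Lambda\tau)$ is a finite union of
weakly special subvarieties. If $S$ is projective, this holds for all
$\Lambda$ and $\tau$.
\end{cor}

For the trivial group, Theorem \ref{main}(a) is the Ax-Lindemann theorem. It
was proved by Pila \cite{P} for products of modular curves, by Ullmo-Yafaev
\cite{UYH} for projective $S$, by Pila-Tsimerman \cite{PT} for $\A_g$, and by
Klingler-Ullmo-Yafaev \cite{KUY} in general. It has since been strengthened to
Ax-Schanuel theorems \cite{MPT, Ch, GK}, and it is an ingredient in the proof
of the Andr\'e-Oort conjecture \cite{T, PST}; see \cite{PS} for a survey.
These transcendence theorems concern analytic sets of positive dimension.
Theorem \ref{main} applies also to a single sequence of points $\pi(h^n\tau)$.
Part (b) then makes the values of modular functions along the sequence
algebraically independent of all linear recurrence sequences; see Corollary
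\ref{jcor}.

Corollary \ref{bounded} corresponds to the fact that the Zariski closure of a
subgroup of an abelian variety is an algebraic group. However, $S$ has no
group law, and a general $h\in G$ induces no algebraic correspondence on it.
Two kinds of orbit are accessible by earlier work. If $\Lambda$ consists of
rational matrices, the orbit lies in a Hecke orbit, and one can use the
Andr\'e-Pink-Zannier conjecture, proved in abelian type by Richard-Yafaev
\cite{RY} through Galois theory. If $\Lambda$ is a unipotent flow, or has
semi-simple Zariski closure without compact factors, then its orbit closures
in $\Gamma\backslash G$ are homogeneous by Ratner \cite{Ra} and Benoist-Quint
\cite{BQ}. For a general diagonalizable $h$ there is no Galois action, and
orbit closures can have non-integral Hausdorff dimension. Corollary
\ref{bounded} shows that the Zariski closure is nevertheless as regular as in
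Ratner's theorem.

Our second theorem concerns the visits of an orbit to a given subvariety.

\begin{thm}\label{ML}
Let $h\in G$ and $\tau\in X$, let $V\subset S$ be a subvariety, and let
$K\subset S$ be compact. Apart from a set of Banach density zero, the integers
$n$ with $\pi(h^n\tau)\in V\cap K$ lie in finitely many arithmetic
progressions, along each of which the points $\pi(h^n\tau)$ are Zariski dense
in a weakly special subvariety of $V$.
\end{thm}

The main step is Theorem \ref{family}: an analytic relation which holds on
$\Gamma\Lambda$, and depends polynomially on $\sigma(\lambda)$, continues to
hold along a product of one-parameter subgroups. Its proof adapts the argument
with jets in Gromov's open-dense orbit theorem \cite{Gr}; for related results
on invariant submanifolds of algebraic flows see Zeghib \cite{Ze}.
One-parameter subgroups need not be algebraic, and we handle them with the
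Ax-Schanuel theorem for $S\times\Gm^r$ due to Chiu \cite{Ch} and Gao-Klingler
\cite{GK}. Thus we do not give a new proof of the classical case. Theorem
\ref{ML} uses in addition an argument of Furstenberg \cite{Fu}, and may be
compared with the theorem of Bell-Ghioca-Tucker \cite{BGT} on Noetherian spaces.

The results fall short of a full Mordell-Lang theorem in two ways. They say
nothing about a sequence $\pi(h^n\tau)$ that tends to infinity in both
directions, and we do not show that the exceptional set in Theorem \ref{ML} is
finite. Both questions concern isolated solutions of overdetermined systems,
and seem to require transcendence results for numbers.

Conventions and quoted results are collected in \S2. In \S3 and \S4 we study
the smallest real analytic set containing $\Gamma\Lambda$, and in \S5 the
images in $S$ of one-parameter subgroups. Theorem \ref{main} is proved in \S6
and Theorem \ref{ML} in \S7.

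\section{Conventions and notation}

\subsection{Shimura varieties}

Let $\bG$ be the semi-simple $\Q$-group of a connected Shimura datum, regarded
as a group of matrices. Put $G=\bG(\R)^+$, with Lie algebra $\g$. Then $G$
acts transitively, with compact stabilizers, on a hermitian symmetric domain
$X$. We realize $X$ as an open subset of an affine chart $\C^m$ of its compact
dual $X^\vee$, on which $\bG(\C)$ acts algebraically.

Let $\Gamma\subset G$ be an arithmetic subgroup and
$\pi:X\to S=\Gamma\backslash X$ the quotient map. By Baily-Borel \cite{BB},
$S$ is quasiprojective and $\pi$ is given in homogeneous coordinates by a
tuple $\theta$ of holomorphic functions on $X$. If $\tau\in X$ and
$K\subset S$ is compact, then
\begin{equation}\label{compact}
\{z\in G:\pi(z\tau)\in K\}=\Gamma C\quad\text{for some compact }C\subset G.
\end{equation}

\subsection{Weakly special subvarieties}

Subvarieties are closed and are identified with their complex points. For
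$r\ge0$ put
$$u=(\pi,\exp):X\times\C^r\to S\times\Gm^r.$$
By an \emph{irreducible algebraic subvariety} of $X\times\C^r$ we mean a
complex analytic irreducible component of its intersection with a subvariety
of $X^\vee\times\C^r$. An irreducible subvariety of $S\times\Gm^r$ is
\emph{weakly special} if it is the image under $u$ of an irreducible algebraic
subvariety. This agrees with the group-theoretic definition \cite{UYS, Ga}.
Taking $r=0$ gives the corresponding notions for $X$ and $S$.

\subsection{Ax-Schanuel}

In this subsection $\Gamma$ is neat. We use the Ax-Schanuel theorem for
variations of mixed Hodge structure \cite{Ch, GK} in the case of the mixed
Shimura variety $S\times\Gm^r$, where it reads as follows.

\begin{thm}\label{AS}
Let $\mathcal U\subset X\times\C^r$ be a connected locally closed complex
submanifold, and let $\mathcal G=\{(x,u(x)):x\in\mathcal U\}$. There is a
weakly special subvariety $Y\supset u(\mathcal U)$ such that
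$$\dim\overline{\mathcal G}\ge\dim\mathcal U+\dim Y.$$
\end{thm}

\begin{lemma}\label{product}
A weakly special subvariety $Y\subset S\times\Gm^r$ which dominates $\Gm^r$
has the form $Y'\times\Gm^r$ with $Y'\subset S$ weakly special.
\end{lemma}

\begin{proof}
Write $Y=u(\widetilde Y)$ with $\widetilde Y$ irreducible algebraic. For a
suitable lift of the base point, the monodromy group of the smooth locus of
$Y$ is a subgroup of $\Gamma\times(2\pi i\Z)^r$ preserving $\widetilde Y$. Let
$H\subset\bG\times\Ga^r$ be the identity component of its Zariski closure.

The image $H_1$ of $H$ in $\bG$ is semi-simple, by \cite{De}, 4.2.9. The image
of $H$ in $\Ga^r$ is everything, since a dominant morphism of smooth
irreducible varieties has image of finite index on fundamental groups. The
derived group of $H$ is therefore $H_1\times\{0\}$, and $H=H_1\times\Ga^r$. So
the Zariski closure of $\widetilde Y$ is invariant under $\C^r$. It follows
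that $\widetilde Y=\widetilde Y'\times\C^r$ with $\widetilde Y'$ irreducible
algebraic in $X$, and we take $Y'=\pi(\widetilde Y')$.
\end{proof}

\subsection{Real analytic sets}

A subset of $G$ will be called \emph{analytic} if it is the common zero set of
a family of real analytic functions defined on the whole of $G$. These are the
$C$-analytic sets of Whitney-Bruhat \cite{WB}. The \emph{analytic closure} of
a set is the smallest analytic set containing it. An analytic set is
\emph{irreducible} if it is non-empty and not a union of two smaller ones, and
its \emph{dimension} is the largest dimension of a submanifold contained in
it. We need the following facts from \cite{WB}.
\begin{enumerate}[label=(A\arabic*)]
\item A locally finite union of analytic sets is analytic.
\item An analytic set is, in a unique way, a locally finite union of
irreducible ones, none of which lies in the union of the others. These are its
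\emph{components}.
\item A proper analytic subset of an irreducible analytic set has smaller
dimension.
\end{enumerate}
For a subvariety $V\subset S$ and any subset $W\subset X$, the set
$$A(V,W)=\{z\in G:\pi(zW)\subset V\}$$
is invariant under left multiplication by $\Gamma$. It is analytic, being
defined by the real and imaginary parts of the functions
$z\mapsto F(\theta(zw))$, where $w\in W$ and $F$ is a homogeneous polynomial
vanishing on $V$.

\section{The analytic closure of an orbit}

In this section and the next, $\Lambda$ is any subgroup of $G$ and $Z$ is the
analytic closure of $\Gamma\Lambda$. The maps $y\mapsto\gamma y\lambda$, with
$\gamma\in\Gamma$ and $\lambda\in\Lambda$, preserve $Z$ and act transitively
on $\Gamma\Lambda$. We call them \emph{symmetries}.

\begin{lemma}\label{smooth}
Near $1$, the set $Z$ is a real analytic submanifold of $G$. It is defined
there by analytic functions $f_1,\dots,f_c$ on $G$ which vanish on all of $Z$
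and have independent differentials at $1$.
\end{lemma}

\begin{proof}
Let $I$ be the ideal of real analytic functions on $G$ vanishing on
$\Gamma\Lambda$. By symmetry, the dimension $c$ of $\{df(p):f\in I\}$ is the
same for all $p\in\Gamma\Lambda$. Choose $f_1,\dots,f_c\in I$ with independent
differentials at $1$, and matrix entries $x_1,\dots,x_d$ completing them to a
system of coordinates at $1$. Fix an invariant volume form $\omega$ on $G$, and
define analytic vector fields $\partial_1,\dots,\partial_d$ on $G$ by
$$(\partial_jf)\,\omega=df_1\wedge\dots\wedge df_c\wedge dx_1\wedge\dots\wedge
df\wedge\dots\wedge dx_d,$$
where $df$ replaces $dx_j$. If $f\in I$, the right side vanishes on
$\Gamma\Lambda$ by the definition of $c$. Hence $\partial_jI\subset I$.

Near $1$, the field $\partial_j$ is a unit times $\partial/\partial x_j$. So
the $\partial_j$ frame the tangent bundle of the manifold
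$M=\{f_1=\dots=f_c=0\}$ there. All iterated derivatives of an $f\in I$ along
these fields lie in $I$, and so vanish at $1$. Therefore $f$ vanishes on a
fixed connected neighbourhood of $1$ in $M$, and $Z=M$ near $1$.
\end{proof}

We keep the notation $d=\dim G-c$ for the dimension of $Z$ at $1$.

\begin{lemma}\label{components}
Each point of $\Gamma\Lambda$ lies on exactly one component of $Z$. Let $Z_0$
be the component through $1$. Then
\begin{enumerate}
\item $Z_0$ is the analytic closure of $\Gamma\Lambda\cap Z_0$;
\item the components of $Z$ are the sets $\gamma Z_0\lambda$;
\item $\dim Z_0=d$, and an analytic set containing a neighbourhood of $1$ in
$Z_0$ contains $Z_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The points lying on at least two components form a proper analytic subset of
$Z$, by (A1) and (A2). It is invariant under the symmetries, so if it met
$\Gamma\Lambda$ it would contain $\Gamma\Lambda$, contrary to the minimality
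of $Z$.

Let $Z_i$ be any component, $Z_i'$ the analytic closure of
$\Gamma\Lambda\cap Z_i$, and $Z_i''$ the union of the other components. Then
$Z=Z_i'\cup Z_i''$ by minimality. As $Z_i$ is irreducible and not contained in
$Z_i''$, we get $Z_i=Z_i'$. This proves (1). It also shows that every
component meets $\Gamma\Lambda$, which gives (2).

Since $Z_0=Z$ near $1$, we have $\dim Z_0\ge d$. Suppose that $Z_0$ contains a
submanifold of dimension $\dim Z_0>d$. The $f_i$ vanish on it and its
codimension is less than $c$, so $df_1\wedge\dots\wedge df_c$ is zero at each
of its points. By (A3) this form is then zero at every point of $Z_0$, which
is false at $1$. Thus $\dim Z_0=d$, and the rest of (3) follows from (A3).
\end{proof}

\begin{definition*}
Let $\Lambda_0$ be the subgroup of those $\lambda\in\Lambda$ such that
$Z_0\lambda=\gamma Z_0$ for some $\gamma\in\Gamma$.
\end{definition*}

\begin{lemma}\label{cosets}
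We have $\Lambda\cap\Gamma Z_0\lambda=\Lambda_0\lambda$ for all
$\lambda\in\Lambda$. The analytic closure of $\Gamma\Lambda_0$ is
$\Gamma Z_0$, and $\Lambda_0$ has property (c) of Theorem \ref{main}.
\end{lemma}

\begin{proof}
The only component through $\lambda\in\Lambda$ is $Z_0\lambda$. So
$\lambda\in\gamma Z_0$ if and only if $Z_0\lambda=\gamma Z_0$. Hence
$\Lambda\cap\Gamma Z_0=\Lambda_0$, and the first assertion follows on
translating. The set $\Gamma Z_0$ is analytic by (A1), and contains
$\Gamma\Lambda_0$. Conversely $\Gamma\Lambda\cap Z_0\subset\Gamma\Lambda_0$,
so the analytic closure of $\Gamma\Lambda_0$ contains $Z_0$, and hence
$\Gamma Z_0$.

If $\Gamma\Lambda_0\lambda$ meets a compact set $C$, then so does some
component $\gamma Z_0\lambda$. Only finitely many components meet $C$, and by
the first assertion each determines the coset $\Lambda_0\lambda$.
\end{proof}

\section{From orbits to one-parameter subgroups}

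Fix a homomorphism $\sigma:\Lambda\to\GL_N(\R)$ and an integer $D\ge0$. Let
$E$ be the space of real polynomials of degree at most $D$ in the entries of
an $N\times N$ matrix $\rho$. We write analytic maps $G\to E$ as functions
$f(y,\rho)$, and let $\I$ be the space of those satisfying
$$f(\gamma\lambda,\sigma(\lambda))=0\qquad
\text{for all }\gamma\in\Gamma,\ \lambda\in\Lambda.$$

\begin{thm}\label{family}
There are $A_i,B_i\in\g$ and $U_i\in M_N(\R)$, for $1\le i\le d$, such that
the maps on $\R^d$ given by
\begin{equation}\label{zt}
z(t)=e^{t_1A_1}\cdots e^{t_dA_d}\,e^{t_dB_d}\cdots e^{t_1B_1},\qquad
\rho(t)=e^{t_dU_d}\cdots e^{t_1U_1}
\end{equation}
have the following properties:
\begin{enumerate}
\item $f(z(t),\rho(t))=0$ for all $f\in\I$ and $t\in\R^d$;
\item $z(\R^d)$ is contained in $Z$ and contains a neighbourhood of $1$ in $Z$.
\end{enumerate}
\end{thm}

Let $\mathcal O_k$ be the finite-dimensional algebra of $k$-jets of functions
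at $1\in G$. For $z\in G$ let $j_z^kf\in\mathcal O_k\otimes E$ be the $k$-jet
at $y=1$ of $f(zy,\rho)$, and put $J_k=j^k_1\I$. A triple
$\eta=(A,B,U)\in\g\oplus\g\oplus M_N(\R)$ acts on analytic maps $G\to E$ by
$$(\eta f)(y,\rho)=\frac{d}{ds}\Big|_{s=0}f(e^{sA}ye^{sB},\rho e^{sU}).$$
Let $L_k$ be the vector space of all $\eta$ such that $j_1^k(\eta f)\in J_k$
for every $f\in\I$. The theorem rests on the next lemma.

\begin{lemma}\label{onto}
For every $k\ge0$ and every $\xi\in T_1Z$ there is $(A,B,U)\in L_k$ with
$A+B=\xi$.
\end{lemma}

\begin{proof}
We omit the superscript $k$. The group $H=G\times\GL_N(\R)$ acts on
$\mathcal O_k\otimes E$ by
$$((b,v)\cdot\phi)(y,\rho)=\phi(b^{-1}yb,\rho v),$$
and this is the restriction of an algebraic representation of
$\bG\times\GL_N$. Given $\gamma\in\Gamma$ and $\lambda\in\Lambda$, put
$f'(y,\rho)=f(\gamma y\lambda,\rho\sigma(\lambda))$. Then $f\mapsto f'$ is a
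bijection of $\I$, and
$f(\gamma\lambda y,\rho)=f'(\lambda y\lambda^{-1},\rho\sigma(\lambda)^{-1})$.
Therefore
\begin{equation}\label{equivariance}
j_{\gamma\lambda}\I=(\lambda,\sigma(\lambda))^{-1}\cdot J_k.
\end{equation}

Choose $F_1,\dots,F_l\in\I$ whose jets at $1$ form a basis of $J_k$, and put
$$P(z)=j_zF_1\wedge\dots\wedge j_zF_l.$$
This is an analytic map from $G$ to $\bigwedge^l(\mathcal O_k\otimes E)$. Let
$O$ be the orbit of $P(1)$ under the algebraic group
$\Gm\times\bG\times\GL_N$, the first factor acting by scalars. By
\eqref{equivariance}, every $z\in\Gamma\Lambda$ satisfies
\begin{equation}\label{closed}
P(z)\in\overline O,\qquad P(z)\wedge j_zf=0\quad\text{for all }f\in\I.
\end{equation}
These conditions define an analytic subset of $G$, so they hold for all
$z\in Z$. For $z\in Z$ near $1$ we have $P(z)\ne0$, and the second condition
says that $P(z)$ is a Pl\"ucker vector of the subspace $j_z\I$.

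The orbit $O$ is smooth, defined over $\R$, and open in $\overline O$. The
orbit map $\R^\times\times H\to O(\R)$ is a submersion, so near $P(1)$ it has
a smooth section through the identity. Take a smooth curve $z_s$ in $Z$ with
$z_0=1$ and velocity $\xi$ at $s=0$. Applying the section to $P(z_s)$ gives,
for small $s$, a smooth curve $(b_s,v_s)$ in $H$ with $(b_0,v_0)=(1,1)$ and
$$j_{z_s}\I=(b_s,v_s)\cdot J_k.$$
Hence, for every $f\in\I$, the $k$-jet at $y=1$ of
$$f(z_sb_s\,y\,b_s^{-1},\ \rho v_s^{-1})$$
lies in $J_k$. Differentiating at $s=0$ shows that
$(\xi+\dot b_0,-\dot b_0,-\dot v_0)\in L_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{family}]
The spaces $L_k$ are finite-dimensional and decrease with $k$, so they are
eventually equal to their intersection $L$. By Lemma \ref{onto} we may choose
$\eta_i=(A_i,B_i,U_i)\in L$, for $1\le i\le d$, such that the $A_i+B_i$ form a
basis of $T_1Z$.

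Let $\mathcal J$ be the space of analytic maps $\phi:G\to E$ with
$j_1^k\phi\in J_k$ for all $k$. It contains $\I$. It is stable under each
$\eta\in L$: given $\phi\in\mathcal J$ and $k$, choose $f\in\I$ with the same
$(k+1)$-jet as $\phi$, and then $j_1^k(\eta\phi)=j_1^k(\eta f)\in J_k$. Taking
$k=0$ shows that all elements of $\mathcal J$ vanish at $(y,\rho)=(1,1)$.

For $f\in\I$, the partial derivatives of $f(z(t),\rho(t))$ at $t=0$ are the
numbers
$$(\eta_d^{a_d}\cdots\eta_1^{a_1}f)(1,1).$$
They all vanish, and (1) follows by analyticity. Applying (1) to functions
independent of $\rho$ gives $z(\R^d)\subset Z$. The partial derivatives of $z$
at $0$ are the $A_i+B_i$, so (2) follows from Lemma \ref{smooth} and the
inverse function theorem.
\end{proof}

\section{Images of one-parameter subgroups}

\begin{thm}\label{flows}
Let $z(t)$ and $\rho(t)$ be any maps of the form \eqref{zt}, and let
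$W\subset X$ be an irreducible algebraic subvariety. Then the Zariski closure
$V$ of $\pi(z(\R^d)W)$ is weakly special. Moreover the Zariski closure of
$$\{(\rho(t),w,\pi(z(t)w)):t\in\R^d,\ w\in W\}$$
contains $\{1\}\times W\times V$.
\end{thm}

\begin{proof}
Both assertions descend along a finite cover of $S$, so we may assume that
$\Gamma$ is neat. For each $i$ choose a $\Z$-basis $(\alpha_{ij})_j$ of the
subgroup of $\C$ generated by $1$ and the eigenvalues of $A_i$, $B_i$ and
$U_i$. Let $r$ be the total number of the $\alpha_{ij}$, and for $t\in\C^d$
put
$$\ell(t)=(\alpha_{ij}t_i)_{i,j}\in\C^r,\qquad q(t)=\exp\ell(t)\in\Gm^r.$$
The linear map $\ell$ is injective. Distinct monomials in $q(t)$ are distinct
characters of $\C^d$, hence linearly independent, so the coordinates of $q(t)$
are algebraically independent functions. By Jordan decomposition, the entries
of $z(t)$ and $\rho(t)$ are polynomials in $t$ and in the coordinates of
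$q(t)$ and their inverses.

Choose a small ball $B\subset\C^d$ about $0$ and a small connected open subset
$W_0$ of the smooth locus of $W$, such that $z(B)W_0\subset X$. A function
which is polynomial in $t$, $q(t)^{\pm1}$, $w$ and $\theta(z(t)w)$ vanishes on
$B\times W_0$ if and only if it vanishes on $\R^d\times W$, by the identity
theorem. So Zariski closures may be computed with either set of parameters.
In particular $V$ is irreducible. Let $R$ be the Zariski closure of the set of
points $(t,q(t),w,\pi(z(t)w))$. Then
\begin{equation}\label{inclusion}
R\subset\C^d\times\Gm^r\times\overline W\times V,
\end{equation}
and the right side is irreducible of dimension $d+r+\dim W+\dim V$.

The map $(t,w)\mapsto(z(t)w,\ell(t))$ embeds $B\times W_0$ as a submanifold
$\mathcal U\subset X\times\C^r$ of dimension $d+\dim W$. Let $\mathcal G$ and
$Y$ be as in Theorem \ref{AS}. Since $Y$ contains the points
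$(\pi(z(t)w),q(t))$, it dominates $\Gm^r$. By Lemma \ref{product},
$Y=Y'\times\Gm^r$ with $Y'$ weakly special, and $V\subset Y'$. The coordinates
of a point of $\mathcal G$ are rational functions of the corresponding point
of $R$. Therefore
$$\dim R\ge\dim\overline{\mathcal G}\ge d+\dim W+r+\dim Y'.$$
It follows that $V=Y'$ and that \eqref{inclusion} is an equality. For the last
assertion, write $\rho(t)$ as a polynomial in $t$ and $q^{\pm1}$, and apply
the resulting morphism to the points of $R$ with $t=0$ and $q=1$.
\end{proof}

\section{Proof of Ax-Lindemann for orbits}

\begin{proof}[Proof of Theorem \ref{main}]
Let $Z_0$ and $\Lambda_0$ be as in \S3. Property (c) is part of Lemma
\ref{cosets}. We shall apply Theorem \ref{family} to the group $\Lambda_0$.
The analytic closure of $\Gamma\Lambda_0$ is $\Gamma Z_0$, which coincides
with $Z_0$ near $1$. So for any choice of $\sigma$ and $D$ we obtain a map $z$
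whose image lies in $\Gamma Z_0$ and contains a neighbourhood of $1$ in $Z_0$.

Let $V\subset S$ be a subvariety, and recall the $\Gamma$-invariant analytic
set $A(V,W)$ of \S2.4. If it contains $\Lambda_0$, then it contains
$\Gamma Z_0$ and hence $z(\R^d)$. Conversely, if it contains $z(\R^d)$, then
it contains $Z_0$ by Lemma \ref{components}(3), and hence $\Lambda_0$. Thus
\begin{equation}\label{same}
S_W=\overline{\pi(z(\R^d)W)}.
\end{equation}
Now (a) follows from Theorem \ref{flows}.

For (b), let $T_W\subset\GL_N(\C)\times X^\vee\times S$ be the Zariski closure
of the points in question. We first show that
\begin{equation}\label{fibre}
\{1\}\times W\times S_W\subset T_W.
\end{equation}
Let $F$ be a polynomial, homogeneous in its last group of variables, such that
$$F(\sigma(\lambda),w,\theta(\lambda w))=0\qquad
\text{for all }\lambda\in\Lambda_0,\ w\in W.$$
Regard $\sigma$ as a homomorphism to $\GL_{2N}(\R)$. In its first argument $F$
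then becomes a polynomial with complex coefficients, of some degree $D$, in
the entries of a real matrix $\rho$. Let $z(t)$ and $\rho(t)$ be given by
Theorem \ref{family} for $\Lambda_0$, $\sigma$ and $D$.

For fixed $w\in W$, the function $(y,\rho)\mapsto F(\rho,w,\theta(yw))$
vanishes at each $(\gamma\lambda,\sigma(\lambda))$, because
$\theta(\gamma\lambda w)$ is proportional to $\theta(\lambda w)$. Its real and
imaginary parts therefore lie in $\I$, and so
$$F(\rho(t),w,\theta(z(t)w))=0\qquad\text{for all }t\in\R^d,\ w\in W.$$
By Theorem \ref{flows} and \eqref{same}, $F$ vanishes on
$\{1\}\times W\times S_W$. This proves \eqref{fibre}.

Finally let $\lambda\in\Lambda_0$. The automorphism
$(\rho,w,s)\mapsto(\rho\sigma(\lambda),\lambda^{-1}w,s)$ carries
$T_{\lambda W}$ onto $T_W$, and $S_{\lambda W}=S_W$. So \eqref{fibre} for
$\lambda W$ gives $\{\sigma(\lambda)\}\times W\times S_W\subset T_W$. Taking
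the Zariski closure of the union over $\lambda$ gives (b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{bounded}]
If $\pi(\Lambda\tau)$ is relatively compact, then $\Lambda_0$ has finite index
by \eqref{compact} and (c). If $\Lambda$ is generated by $h$ and $\Lambda_0$
has infinite index, then $h$ has infinite order and $\Lambda_0$ is trivial. In
that case \eqref{compact} and (c) show that $\pi(h^n\tau)$ tends to infinity.
So the index is finite under either hypothesis. The Zariski closure of
$\pi(\Lambda\tau)$ is the union of the weakly special subvarieties
$S_{\lambda\tau}$, one for each coset $\Lambda_0\lambda$.
\end{proof}

We spell out a consequence for the modular function $j$. Write $\Phi_M$ for
the modular polynomials. By a linear recurrence sequence we mean a fixed
linear combination of the entries of $Q^n$, for $n\in\Z$, where
$Q\in\GL_N(\C)$.

\begin{cor}\label{jcor}
Let $h\in\SL_2(\R)$ and $\tau\in\Hh_1$, and suppose that $j_n=j(h^n\tau)$ does
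not tend to infinity as $|n|\to\infty$. Suppose there is a polynomial relation
$$\sum_\alpha c_\alpha(n)\,j_n^{\alpha_0}j_{n+1}^{\alpha_1}\cdots
j_{n+k}^{\alpha_k}=0\qquad(n\in\Z)$$
whose coefficients are linear recurrence sequences, not all identically zero.
Then there is an arithmetic progression on which $j_n$ is constant, or on which
$\Phi_M(j_n,j_{n+l})=0$ for some fixed $M\ge1$ and $1\le l\le k$.
\end{cor}

\begin{proof}
We may assume that $h$ has infinite order. Take $S=\A_1^{k+1}$, the group
generated by $(h,\dots,h)$, and the point $(\tau,h\tau,\dots,h^k\tau)$. The
hyperbolic distance between $h^n\tau$ and $h^{n+i}\tau$ is independent of $n$,
so the orbit does not tend to infinity in $S$. Hence $\Lambda_0$ has some
finite index $a$. Along each residue class modulo $a$, the points
$(j_n,\dots,j_{n+k})$ have weakly special Zariski closure.

Choose a class on which some $c_\alpha$ is not identically zero. Express all
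the $c_\alpha$ through the powers of one matrix $Q$, and apply Theorem
\ref{main}(b) with $\sigma$ sending $(h^a,\dots,h^a)$ to $Q^a$ and with $W$ a
point of the orbit in that class. If the closure along the class were $S$,
then every $c_\alpha$ would vanish on the class. So it is a proper weakly
special subvariety of $\A_1^{k+1}$. On such a subvariety some coordinate is
constant, or two coordinates satisfy a modular equation; see \cite{P}.
\end{proof}

\section{Application to Mordell-Lang}

We prove a version of Theorem \ref{ML} for every countable subgroup
$\Lambda\subset G$. The notation $Z$, $Z_0$, $d$, $\Lambda_0$ is that of \S3.
Let $\mu$ be a probability measure on $\Lambda$ whose support generates
$\Lambda$ as a group. A \emph{stationary mean} is a finitely additive
probability measure $\mathfrak m$, defined on all subsets of $\Lambda$, such
that
$$\mathfrak m(\Sigma)=\sum_{\lambda\in\Lambda}\mu(\lambda)\,
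\mathfrak m(\Sigma\lambda^{-1})\qquad\text{for all }\Sigma\subset\Lambda.$$
Right-invariant means are stationary. So are limits along non-principal
ultrafilters of the averages $\frac1n(\mu+\mu^{*2}+\dots+\mu^{*n})$.

\begin{thm}\label{mean}
Let $\tau\in X$, let $V\subset S$ be a subvariety and let $K\subset S$ be
compact. Then every stationary mean vanishes on
$$\Sigma=\{\lambda\in\Lambda:\pi(\lambda\tau)\in V\cap K,\
S_{\lambda\tau}\not\subset V\}.$$
\end{thm}

Fix a stationary mean $\mathfrak m$. For a $\Gamma$-invariant analytic set
$Y\subset G$ put
$$\nu(Y)=\sup_C\ \mathfrak m(\Lambda\cap Y\cap\Gamma C),$$
where $C$ runs over the compact subsets of $G$. Exhausting $G$ by compact sets
and using monotone convergence, we find that
\begin{equation}\label{stationary}
\nu(Y)=\sum_{\lambda\in\Lambda}\mu(\lambda)\,\nu(Y\lambda^{-1}).
\end{equation}

Call a non-empty $\Gamma$-invariant analytic set a \emph{piece} if $\Gamma$
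permutes its components transitively. By (A3), a proper $\Gamma$-invariant
analytic subset of a piece has smaller dimension. By (A1) and (A2), every
$\Gamma$-invariant analytic set $Y$ is a locally finite union of pieces. Only
finitely many of them meet a given $\Gamma C$, so if $\nu(Y)>0$ then $\nu$ is
positive on one of them.

\begin{lemma}\label{null}
If $Y$ is a $\Gamma$-invariant analytic set with $\dim Y<d$, then $\nu(Y)=0$.
\end{lemma}

\begin{proof}
Suppose not, and let $e<d$ be the least dimension of a piece on which $\nu$ is
positive. Two distinct pieces of dimension $e$ meet in a set of smaller
dimension, on which $\nu$ vanishes. So the values of $\nu$ on the pieces of
dimension $e$ have sum at most $1$. They therefore have a positive maximum,
attained on a finite set $\mathcal M$ of pieces.

By \eqref{stationary}, if $Y'\in\mathcal M$ and $\mu(\lambda)>0$ then
$Y'\lambda^{-1}\in\mathcal M$. As $\mathcal M$ is finite and the support of
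$\mu$ generates $\Lambda$, the group $\Lambda$ permutes $\mathcal M$. The
union of the members of $\mathcal M$ is thus an analytic set invariant under
all the symmetries. It meets $\Lambda$, since $\nu$ is positive on it. So it
contains $\Gamma\Lambda$, and hence $Z$. This contradicts $e<d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mean}]
For $\lambda\in\Sigma$ put
$$Y_\lambda=\Gamma Z_0\lambda\cap A(V,\{\tau\}).$$
This is a $\Gamma$-invariant analytic set which contains $\lambda$ and depends
only on the coset $\Lambda_0\lambda$. It does not contain the whole coset,
because $S_{\lambda\tau}\not\subset V$. So it is a proper subset of the piece
$\Gamma Z_0\lambda$, which has dimension $d$, and $\nu(Y_\lambda)=0$ by Lemma
\ref{null}. By \eqref{compact} we have $\Sigma\subset\Gamma C$ for a compact
set $C$. By Theorem \ref{main}(c), finitely many of the $Y_\lambda$ cover
$\Sigma$. Hence $\mathfrak m(\Sigma)=0$.
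\end{proof}

\begin{proof}[Proof of Theorem \ref{ML}]
If $h$ has finite order, the sequence is periodic, and the theorem holds
because points are weakly special. Otherwise identify
$\Lambda=\langle h\rangle$ with $\Z$. If $\Lambda_0$ is trivial, then only
finitely many $\pi(h^n\tau)$ lie in $K$. So suppose that $\Lambda_0=a\Z$ with
$a\ge1$, and take the progressions $b+a\Z$ for which $S_{h^b\tau}\subset V$.
The integers outside them with $\pi(h^n\tau)\in V\cap K$ form the set $\Sigma$
of Theorem \ref{mean}. If $\Sigma$ had positive upper Banach density, a limit
of uniform measures on suitable long intervals would be an invariant mean
giving it positive mass. Theorem \ref{mean} excludes this.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BB} W. Baily and A. Borel, Compactification of arithmetic quotients
of bounded symmetric domains, \emph{Ann. of Math.} {\bf 84} (1966).

\bibitem{BGT} J. Bell, D. Ghioca and T. Tucker, The dynamical Mordell-Lang
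problem for Noetherian spaces, \emph{Funct. Approx. Comment. Math.} {\bf 53}
(2015).

\bibitem{BQ} Y. Benoist and J.-F. Quint, Stationary measures and invariant
subsets of homogeneous spaces (III), \emph{Ann. of Math.} {\bf 178} (2013).

\bibitem{Ch} K. C. T. Chiu, Ax-Schanuel for variations of mixed Hodge
structures, \emph{Math. Ann.} {\bf 391} (2025).

\bibitem{De} P. Deligne, Th\'eorie de Hodge II, \emph{Publ. Math. IH\'ES}
{\bf 40} (1971).

\bibitem{Fu} H. Furstenberg, Noncommuting random products, \emph{Trans. Amer.
Math. Soc.} {\bf 108} (1963).

\bibitem{Ga} Z. Gao, Towards the Andr\'e-Oort conjecture for mixed Shimura
varieties: the Ax-Lindemann theorem and lower bounds for Galois orbits of
special points, \emph{J. Reine Angew. Math.} {\bf 732} (2017).

\bibitem{GK} Z. Gao and B. Klingler, The Ax-Schanuel conjecture for variations
of mixed Hodge structures, \emph{Math. Ann.} {\bf 388} (2024).

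\bibitem{Gr} M. Gromov, Rigid transformations groups, in \emph{G\'eom\'etrie
diff\'erentielle (Paris, 1986)}, Hermann, 1988.

\bibitem{KUY} B. Klingler, E. Ullmo and A. Yafaev, The hyperbolic
Ax-Lindemann-Weierstrass conjecture, \emph{Publ. Math. IH\'ES} {\bf 123}
(2016).

\bibitem{MPT} N. Mok, J. Pila and J. Tsimerman, Ax-Schanuel for Shimura
varieties, \emph{Ann. of Math.} {\bf 189} (2019).

\bibitem{P} J. Pila, O-minimality and the Andr\'e-Oort conjecture for $\C^n$,
\emph{Ann. of Math.} {\bf 173} (2011).

\bibitem{PS} J. Pila, On the work of Jacob Tsimerman, arXiv:2611.30644.

\bibitem{PST} J. Pila, A. Shankar and J. Tsimerman, Canonical heights on
Shimura varieties and the Andr\'e-Oort conjecture, with an appendix by
H. Esnault and M. Groechenig, arXiv:2109.08788.

\bibitem{PT} J. Pila and J. Tsimerman, Ax-Lindemann for $\A_g$, \emph{Ann. of
Math.} {\bf 179} (2014).

\bibitem{Ra} M. Ratner, Raghunathan's topological conjecture and distributions
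of unipotent flows, \emph{Duke Math. J.} {\bf 63} (1991).

\bibitem{RY} R. Richard and A. Yafaev, Generalised Andr\'e-Pink-Zannier
conjecture for Shimura varieties of abelian type, \emph{Publ. Math. IH\'ES}
{\bf 141} (2025).

\bibitem{T} J. Tsimerman, The Andr\'e-Oort conjecture for $\A_g$, \emph{Ann.
of Math.} {\bf 187} (2018).

\bibitem{UYS} E. Ullmo and A. Yafaev, A characterization of special
subvarieties, \emph{Mathematika} {\bf 57} (2011).

\bibitem{UYH} E. Ullmo and A. Yafaev, Hyperbolic Ax-Lindemann theorem in the
cocompact case, \emph{Duke Math. J.} {\bf 163} (2014).

\bibitem{WB} H. Whitney and F. Bruhat, Quelques propri\'et\'es fondamentales
des ensembles analytiques-r\'eels, \emph{Comment. Math. Helv.} {\bf 33}
(1959).

\bibitem{Ze} A. Zeghib, Sur une notion d'autonomie de syst\`emes dynamiques,
appliqu\'ee aux ensembles invariants des flots d'Anosov alg\'ebriques,
\emph{Ergodic Theory Dynam. Systems} {\bf 15} (1995).

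\end{thebibliography}

\end{document}
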